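\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[hmargin=20mm,vmargin=30mm]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newcommand\A{\mathbb{A}}
\newcommand\C{\mathbb{C}}
\newcommand\Q{\mathbb{Q}}
\newcommand\Z{\mathbb{Z}}
\newcommand\GL{\mathrm{GL}}
\newcommand\SL{\mathrm{SL}}
\newcommand\Sp{\mathrm{Sp}}
\newcommand\Mp{\mathrm{Mp}}
\newcommand\Ad{\mathrm{Ad}}
\newcommand\Sym{\mathrm{Sym}}
\newcommand\oo{\mathfrak{o}}
\newcommand\NN{\mathcal{N}}
\newcommand\PP{\mathcal{P}}
\newcommand\WW{\mathcal{W}}
\DeclareMathOperator*{\avg}{avg}

\title{Central values of quadratic twists and cusp forms on $\Mp_4$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the first moment of the central values of the quadratic twists of a symplectic cuspidal representation of $\GL_4$ over a number field is $O(X^{6/5+\epsilon})$. The quadratic large sieve gives $O(X^{3/2+\epsilon})$.
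\end{abstract}

\tableofcontents

\section{Introduction}

Gan--Ichino \cite{gi1,gi2} determined the automorphic discrete spectrum of the metaplectic group $\Mp_4$, and W.-W.~Li \cite{wli} has treated $\Mp_{2n}$ in general. One motivation for this theory is its link with the central values $L(\frac12,\Pi\times\chi)$, where $\Pi$ is a symplectic cuspidal automorphic representation of $\GL_{2n}$ and $\chi$ is a quadratic character. Indeed, by Waldspurger \cite{w} for $n=1$ and Lapid--Mao \cite{lm2,lm3} in general, these values are essentially the squared absolute values of the Whittaker coefficients of cusp forms on $\Mp_{2n}$. When $n=1$, Parseval's identity then controls the first moment
\begin{equation}\label{eq:moment}
 \sum_{C(\chi)\le X}L(\tfrac12,\Pi\times\chi).
\end{equation}
When $n\ge2$, a cusp form is no longer the sum of its Whittaker terms, and this argument breaks down.

The moment \eqref{eq:moment} is expected to be $O(X^{1+\epsilon})$. Up to degree $3$, it can be studied by multiple Dirichlet series \cite{bfh2}. In degree $4$, the expected bound is known when the $L$-function is a product of two $L$-functions of degree $2$: one applies the quadratic large sieve \cite{hb,gl} to each factor. X.~Li \cite{li2} has even obtained an asymptotic formula for the square of a modular $L$-function (see also \cite{mixed}). A cuspidal representation of $\GL_4$ has no such factorization. Here the large sieve gives $O(X^{3/2+\epsilon})$, and we know of no better exponent in the literature. (The work of Radziwi{\l}{\l}--Yang \cite{ry} on $\GL_4$ concerns the much larger family of Dirichlet characters of arbitrary order.)

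Our aim is to show that \eqref{eq:moment} is $O(X^{6/5+\epsilon})$ when $n=2$, over any number field (see Theorem \ref{t:main}). We do not assume the Ramanujan conjecture. We do not reach the expected exponent $1$, and we prove no lower bound. As an application, we obtain cancellation on average in the class group sums of Fourier coefficients of Siegel cusp forms of degree $2$ (see Corollary \ref{c:siegel}).

The proof uses no approximate functional equation. The Whittaker coefficients of a cusp form $f$ on $\Mp_4$ are all contained in its Fourier--Jacobi coefficient of index $0$, so we have to bound the norm of that coefficient. Consider the two commuting copies of $\Mp_2$ in $\Mp_4$. A Hecke operator at $p$ of the first copy amplifies the coefficients whose index is divisible by $p^2$, including the one of index $0$. Poisson summation on the symplectic space exchanges the two copies (see Proposition \ref{p:recip}). The second copy lies in the Jacobi group, so its Hecke operator can be estimated by the spectral theory of $\SL_2$.

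The integral from which we start is the Rankin--Selberg integral of Kohnen--Skoruppa \cite{ks}, which Gritsenko \cite{gr} studied in paramodular level. The role of the coefficient of index $0$ goes back to Piatetski-Shapiro \cite{ps}. The exchange of a level with a Hecke eigenvalue is analogous to the spectral reciprocity of Blomer--Khan \cite{bk}, and the device of averaging over an auxiliary level is due to Iwaniec \cite{iw}.

\subsection*{Notation}

Let $F$ be a number field, $\A$ its ring of ad\`eles, and $\psi$ a nontrivial character of $\A/F$. For $d\in F^\times$, let $\chi_d$ be the quadratic character associated to $F(\sqrt d)$. Let $C(\chi)$ be the norm of the conductor of $\chi$. All $L$-functions are taken without their archimedean factors. For a finite place $p$, let $\oo_p$ be the ring of integers of $F_p$, $\varpi$ a uniformizer, and $q=q_p$ the order of the residue field. For $y>0$, let $\lambda(y)$ be the id\`ele equal to $y^{1/[F:\Q]}$ at the archimedean places and to $1$ elsewhere, so that $|\lambda(y)|=y$. For an algebraic group $H$, we write $[H]=H(F)\backslash H(\A)$. We use Tamagawa measures, and every quotient $[H]$ below has volume $1$. The letter $\epsilon$ denotes an arbitrarily small positive number, which may change from line to line.

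\section{The first moment}

In this section, we state the main result and reduce it to two propositions.

\subsection{Statement of the main theorem}

Let $\Pi$ be an irreducible unitary cuspidal automorphic representation of $\GL_4(\A)$. Assume that $\Pi$ is symplectic, i.e.~$L(s,\Pi,\wedge^2)$ has a pole at $s=1$. Then $L(\frac12,\Pi\times\chi)\ge0$ for every quadratic character $\chi$ by \cite{lr}.

\begin{thm}\label{t:main}
For $X\ge1$, we have
\[
 \sum_{C(\chi)\le X}L(\tfrac12,\Pi\times\chi)\ll_{F,\Pi,\epsilon}X^{\frac65+\epsilon},
\]
where the sum is over the quadratic characters of $\A^\times/F^\times$.
\end{thm}

In particular, $L(\frac12,\Pi\times\chi)\le C(\chi)^{1/5+\epsilon}$ for a set of $\chi$ of density one, whereas the convexity bound is $C(\chi)^{1+\epsilon}$. The theorem applies for instance to cuspidal symmetric cube lifts from $\mathrm{PGL}_2$. It also has the following consequence.

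\begin{cor}\label{c:siegel}
Let $a(T)$ be the Fourier coefficients of a cuspidal Hecke eigenform of even weight $k$ for $\Sp_4(\Z)$ which is not a Saito--Kurokawa lift. For a fundamental discriminant $D<0$, let $B(D)$ be the sum of $a(T)$ over the $\SL_2(\Z)$-classes of positive definite half-integral matrices $T$ of discriminant $D$. Then
\[
 \sum_{|D|\le X}|B(D)|^2\ll X^{k+\frac15+\epsilon}.
\]
\end{cor}

\begin{proof}
By \cite{pss}, the eigenform transfers to a symplectic cuspidal representation $\Pi$ of $\GL_4$. By B\"ocherer's conjecture, proved by Furusawa--Morimoto \cite{fm}, we have $|B(D)|^2\ll|D|^{k-1}L(\frac12,\Pi\times\chi_D)$.
\end{proof}

The Cauchy--Schwarz inequality and the Rankin--Selberg method give the exponent $k+\frac12$ here.

\subsection{Groups}\label{ss:groups}

Let $W=H_1\oplus H_2$ be a $4$-dimensional symplectic space over $F$, where $H_1,H_2$ are orthogonal hyperbolic planes and $H_i$ has a symplectic basis $w_i,w_i^*$. Put $G=\Sp(W)$ and $G_i=\Sp(H_i)$. We use the following notation:
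\begin{itemize}
\item $t(a_1,a_2)\in G$ is the element sending $w_i$ to $a_iw_i$ and $w_i^*$ to $a_i^{-1}w_i^*$;
\item $N$ is the maximal unipotent subgroup stabilizing the flag $Fw_1\subset Fw_1+Fw_2$, and $N_2=N\cap G_2$;
\item $J=G_2\ltimes U$ is the stabilizer of $w_1$, i.e.~the Jacobi group, where $U$ is a Heisenberg group;
\item $Z=N\cap G_1=\{z(b)\}$ is the center of $U$, where $z(b)w_1^*=w_1^*+bw_1$.
\end{itemize}
A tilde denotes the preimage in the metaplectic cover. We regard $G(F)$ and $N(\A)$ as subgroups of $\Mp_4(\A)$. When only absolute values matter, we do not distinguish an element of $G(\A)$ from its preimages.

Fix a finite set $S$ of places containing the archimedean and dyadic places and those where $\Pi$ or $\psi$ is ramified, and such that the ring $\oo_S$ of $S$-integers is principal. For $p\notin S$, let $\Lambda_p$ be the $\oo_p$-span of the basis of $W$, and put $\Lambda_p^\circ=\Lambda_p\smallsetminus\varpi\Lambda_p$. The cover splits uniquely over the stabilizer $K_p$ of $\Lambda_p$. Put $K^S=\prod_{p\notin S}K_p$.

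Put $W(\A)^\circ=G(\A)w_1$. The complement of this set in $W(\A)$ has measure zero, and the map $g\mapsto g^{-1}w_1$ is a measure-preserving bijection from $J(\A)\backslash G(\A)$ onto it. Let $|x|=\prod_v|x_v|_v$ be the usual height on $W(\A)^\circ$, so that $|ax|=|a||x|$ for $a\in\A^\times$. Since $\oo_S$ is principal, we can prescribe the norms $|x_p|_p$ for all $p\notin S$ by multiplying $x$ by an element of $F^\times$. By the unit theorem, there is therefore a compact set $\Omega\subset G(F_S)$ such that every $x\in W(\A)^\circ$ can be written as
\begin{equation}\label{eq:reduction}
 x=\gamma g^{-1}w_1,\qquad \gamma\in F^\times,\quad g\in t(\lambda(|x|)^{-1},1)\,\Omega K^S.
\end{equation}

\subsection{The coefficient of index $0$}

Let $L^2_{\Pi,\psi}(\Mp_4)$ be the near equivalence class in the genuine discrete spectrum with parameter $\Pi$. For $p\notin S$, the local packet of $\Pi_p$ consists of a single unramified representation, and the other local packets are finite. Hence the multiplicity formula \cite{gi1}, \cite[Theorem 2.1]{gi2} shows that $L^2_{\Pi,\psi}(\Mp_4)$ is a multiplicity-free sum of finitely many irreducible representations $\pi$, which are unramified outside $S$. They are cuspidal (see \cite[\S6]{gi2}). This is our only use of the endoscopic classification in the proof of Theorem \ref{t:main}. The Satake parameters $\alpha_1^{\pm1},\alpha_2^{\pm1}$ of $\pi_p$ are those of the unitary generic representation $\Pi_p$, so that
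\begin{equation}\label{eq:satake}
 q^{-\frac12}<|\alpha_i|<q^{\frac12}.
\end{equation}

Let $f$ be a smooth vector in such $\pi$. Then $f$ and its derivatives are bounded. Put $f_Z(g)=\int_{[Z]}f(zg)\,dz$. For $x=g^{-1}w_1\in W(\A)^\circ$, put
\[
 \NN(f;x)=\int_{[J]}|f(jg)|^2\,dj,\qquad \NN_0(f;x)=\int_{[J]}|f_Z(jg)|^2\,dj.
\]
These functions are invariant under $F^\times$, and $\NN_0(f;x)\le\NN(f;x)\le\|f\|_\infty^2$. For $y>0$, put
\[
 M_f(y)=y^{-4}\int_{F^\times\backslash\{y/2\le|x|\le2y\}}\NN_0(f;x)\,dx.
\]
The domain has volume proportional to $y^4$, so that $M_f(y)\ll1$.

\begin{prop}\label{p:whittaker}
There are finitely many smooth $K^S$-fixed vectors $f_1,\dots,f_r$, each lying in an irreducible summand of $L^2_{\Pi,\psi}(\Mp_4)$, such that
\[
 \sum_dL(\tfrac12,\Pi\times\chi_d)\ll X^2\sum_{i=1}^rM_{f_i}(X^{\frac12})
\]
for $X\ge1$. Here $d$ runs over the squarefree elements of $\oo_S$ with $X\le|d|_S\le2X$, modulo $(\oo_S^\times)^2$.
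\end{prop}

\begin{prop}\label{p:decay}
Let $f$ be a smooth $K^S$-fixed vector in an irreducible summand $\pi$ of $L^2_{\Pi,\psi}(\Mp_4)$. Then, for $y\ge1$, we have
\[
 M_f(y)\ll_{f,\epsilon}y^{-\frac85+\epsilon}.
\]
\end{prop}

Every quadratic character is $\chi_d$ for some squarefree $d\in\oo_S$, and $C(\chi_d)\asymp|d|_S$. Thus Theorem \ref{t:main} follows from these propositions by a dyadic decomposition. They will be proved in \S\ref{s:whittaker} and \S\ref{s:recip}, respectively.

\section{Whittaker coefficients}\label{s:whittaker}

In this section, we relate the central values to $\NN_0(f;x)$.

\subsection{The formula of Lapid--Mao}

For $d\in F$, define a character of $[N]$ by $\psi_{N,d}(n)=\psi(n_1+dn_2)$, where $n_1$ and $n_2$ are coordinates on the short and long simple root groups, respectively. We scale $n_2$ by an $S$-unit so as to agree with the conventions of \cite{lm3}. Put
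\[
 \WW_d(f;g)=\int_{[N]}f(ng)\psi_{N,d}(n)^{-1}\,dn.
\]
For a finite set $S'$ of places and $d\in F_{S'}^\times$, let
\[
 I_{S',d}(f)=\int^{\mathrm{st}}_{N(F_{S'})}(\pi(n)f,f)\,\psi_{N,d}(n)^{-1}\,dn
\]
be the regularized integral of \cite[\S2]{lm1}. It is continuous in the smooth vector $f$. Conjugating by $t(a,a)$ for $a\in F_S^\times$, we obtain
\begin{equation}\label{eq:scaling}
 I_{S,da^2}(f)=|a|_S^{-6}\,I_{S,d}(\pi(t(a,a))f).
\end{equation}

Let $d\in\oo_S$ be squarefree and assume that $L(\frac12,\Pi\times\chi_d)\ne0$. The descent \cite{grs} of $\Pi\otimes\chi_d$ with respect to $\psi_{N,d}$ is an irreducible $\psi_{N,d}$-generic summand $\pi^d$ of $L^2_{\Pi,\psi}(\Mp_4)$. Let $S'$ be the union of $S$ and the set of primes dividing $d$. Then \cite[Theorem 6.2]{lm2} (see also \cite[\S1]{lm3}) says that, for any $K^{S'}$-fixed $f\in\pi^d$,
\[
 |\WW_d(f;1)|^2=c_F\prod_{v\in S'}c_v^{-1}\cdot\frac{\zeta^{S'}(2)\zeta^{S'}(4)L^{S'}(\frac12,\Pi\times\chi_d)}{L^{S'}(1,\Pi,\Sym^2)}\cdot I_{S',d}(f).
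\]
Here $c_F>0$ depends only on the measures, and $c_v\ne0$ depends only on $\Pi_v\otimes\chi_{d,v}$. Moreover, $c_v=\pm1$ for finite $v$ by \cite{lm3}. By Lemma \ref{l:unram} below, the local integral at a prime $p\notin S$ dividing $d$ is $\zeta_p(2)\zeta_p(4)/L(1,\Pi_p,\Sym^2)$ on the unramified unit vector. For $v\in S$, there are finitely many possibilities for $\chi_{d,v}$, and the local standard $L$-factors have no pole at $\frac12$. Hence, for $K^S$-fixed $f\in\pi^d$ and $g\in G(F_S)$, we have
\begin{equation}\label{eq:lm}
 |\WW_d(f;g)|^2\asymp L(\tfrac12,\Pi\times\chi_d)\,|I_{S,d}(\pi^d(g)f)|,
\end{equation}
with implied constants independent of $d$, $f$, $g$.

\subsection{Parseval's identity}

We expand $f_Z$ along the abelian group $[U/Z]$. The constant term vanishes by cuspidality. The nontrivial characters form a single $G_2(F)$-orbit, and the stabilizer of $u\mapsto\psi(u_1)$ is $N_2(F)$. Thus, taking the coefficient with respect to this character gives a $\widetilde G_2(\A)$-equivariant isometry
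\begin{equation}\label{eq:isometry}
 \{\text{$Z(\A)$-invariant $\varphi\in L^2(J(F)\backslash\widetilde J(\A))$ with zero constant term along $U$}\}
 \longrightarrow L^2(N_2(F)\backslash\widetilde G_2(\A)).
\end{equation}
Expanding further along $[N_2]$, we obtain
\begin{equation}\label{eq:parseval}
 \NN_0(f;g^{-1}w_1)=\int_{N_2(\A)\backslash G_2(\A)}\sum_{d\in F}|\WW_d(f;hg)|^2\,dh.
\end{equation}

\subsection{Proof of Proposition \ref{p:whittaker}}

Put $y=X^{1/2}$. By the unit theorem, we may take the representatives $d$ in $\lambda(X)\mathcal C$ for a fixed compact set $\mathcal C\subset F_S^\times$. Let $\delta\in\mathcal C$. For each summand $\pi$ on which $I_{S,\delta}$ is nonzero, choose a $K^S$-fixed vector $f\in\pi$ with $I_{S,\delta}(f)\ne0$. Choose small compact neighborhoods of the identity $\mathcal U\subset F_S^\times$, $\mathcal V\subset G(F_S)$, $\mathcal V'\subset G_2(F_S)$ such that
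\[
 |I_{S,\delta}(\pi(t(u,u)k'k)f)|\gg1\qquad(u\in\mathcal U,\ k\in\mathcal V,\ k'\in\mathcal V')
\]
for each of these $f$. Finitely many of the sets $\{\delta u^2\,|\,u\in\mathcal U\}$ cover $\mathcal C$. It therefore suffices to fix $\delta$ and $\pi$ and to bound the sum $\Sigma$ of the nonzero central values over those $d$ for which $\pi^d=\pi$ and $d=\delta(\lambda(y)u)^2$ with $u\in\mathcal U$. By \eqref{eq:scaling} and \eqref{eq:lm}, there is no such $d$ if $I_{S,\delta}$ vanishes on $\pi$.

Take $g\in t(\lambda(y)^{-1},1)\mathcal VK^S$ and $h\in t(1,\lambda(y)^{-1})\mathcal V'(K^S\cap G_2(\A))$. Then \eqref{eq:scaling} and \eqref{eq:lm} give
\[
 |\WW_d(f;hg)|^2\gg y^{-6}L(\tfrac12,\Pi\times\chi_d)
\]
for each $d$ in the sum. These $h$ cover a subset of $N_2(\A)\backslash G_2(\A)$ of volume $\gg y^2$. Hence $\NN_0(f;g^{-1}w_1)\gg y^{-4}\Sigma$ by \eqref{eq:parseval}. The vectors $g^{-1}w_1$ form the dilate by $\lambda(y)$ of a fixed small neighborhood of $w_1$. Its image modulo $F^\times$ has volume $\gg y^4$ and lies in the domain defining $M_f(y)$. Thus $M_f(y)\gg X^{-2}\Sigma$, as required.

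\section{Hecke operators}\label{s:hecke}

In this section, we introduce the Hecke operators of the two copies of $\Mp_2$. From now on, $f$ and $\pi$ are as in Proposition \ref{p:decay}. Fix $p\notin S$, and write $\Lambda=\Lambda_p$, $K=K_p$, $K_i=K\cap G_i(F_p)$. Implied constants may depend on $f$ but not on $p$.

\subsection{Neighboring lattices}

Put $a=t(\varpi,1)$ and fix a preimage $\tilde a$. The splittings of $K$ and $aKa^{-1}$ agree on their intersection, since the unramified matrix coefficient of the Weil representation does not vanish at $\tilde a$. We call a lattice $\Lambda'=ka\Lambda$ with $k\in K$ a \emph{neighbor} of $\Lambda$. These are the self-dual lattices meeting $\Lambda$ in a sublattice of index $q$. The vector
\[
 f_{\Lambda'}=\pi(k\tilde a)f
\]
depends only on $\Lambda'$, and $\pi(k')f_{\Lambda'}=f_{k'\Lambda'}$ for $k'\in K$.

The image of $\varpi\Lambda'$ in $\overline\Lambda=\Lambda/\varpi\Lambda$ is a line, and each line $\ell$ arises from exactly $q$ neighbors. Let $f_\ell$ be the sum of the corresponding $q$ vectors $f_{\Lambda'}$. Let $\overline H_i\subset\overline\Lambda$ be the reduction of $H_i$, and put
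\[
 Tf=\sum_\ell f_\ell,\qquad T_if=\sum_{\ell\subset\overline H_i}f_\ell.
\]
The $q^2+q$ neighbors occurring in $T_i$ form one $K_i$-orbit, so that $T_i$ is the usual Hecke operator of $\widetilde G_i(F_p)$. If $s\in K$ is the element interchanging $(w_1,w_1^*)$ and $(w_2,w_2^*)$, then $\pi(s)T_1f=T_2f$. Also, $T_1f$ is fixed by the stabilizer $K'$ of $\overline H_1$ in $K$.

\begin{lem}\label{l:hecke}
We have $\|T_1f\|^2\ll q^2$ and, uniformly in $g\in G(\A)$,
\[
 \int_K|T_1f(gk)|^2\,dk\ll q^3,
\]
where $dk$ is the probability Haar measure.
\end{lem}

\begin{proof}
We have $Tf=\mu f$ for a scalar $\mu$. Evaluating $T$ on the unramified vector in the principal series and taking absolute values, we see that $|\mu|$ is at most the corresponding eigenvalue for the linear group with parameters $|\alpha_1|,|\alpha_2|$. Hence, by \eqref{eq:satake},
\[
 |\mu|\le q^2\sum_{i=1}^2(|\alpha_i|+|\alpha_i|^{-1})+q^2-1\ll q^{\frac52}.
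\]

The group $K$ acts transitively on the nondegenerate planes in $\overline\Lambda$, and two lines span such a plane if and only if they are not orthogonal. Therefore
\[
 \int_K|T_1f(gk)|^2\,dk=(q+1)\avg_\ell|f_\ell(g)|^2+q(q+1)\avg_{\ell\not\perp\ell'}f_\ell(g)\overline{f_{\ell'}(g)}.
\]
Let $B$ be the incidence matrix of the relation $\ell\perp\ell'$. The diagonal entries of $B^2$ are $q^2+q+1$ and the other entries are $q+1$. So $B$, and hence the incidence matrix of $\ell\not\perp\ell'$, has norm $q$ on functions of mean zero. The latter matrix has row sums $q^3$. Since $|\avg_\ell f_\ell|\le q^{-3}|\mu f|$, it follows that
\begin{equation}\label{eq:K-average}
 \int_K|T_1f(gk)|^2\,dk\ll q\avg_\ell|f_\ell(g)|^2+q|f(g)|^2.
\end{equation}
As $|f_\ell(g)|\le q\|f\|_\infty$, this proves the second assertion.

Two distinct neighbors $\Lambda',\Lambda''$ with the same line are neighbors of each other. Hence
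\[
 |(f_{\Lambda'},f_{\Lambda''})|=\frac{|\mu|\,\|f\|^2}{q^4+q^3+q^2+q}\ll q^{-\frac32},
\]
so that $\|f_\ell\|^2\ll q$. Integrating \eqref{eq:K-average} over $[G]$, we obtain the first assertion.
\end{proof}

\subsection{A relation for $\Mp_2$}

Let $R$ be a genuine unitary representation of $\widetilde G_2(F_p)$ and $\varphi$ a $K_2$-fixed vector. Put
\[
 E_p(\varphi)=\|T_2\varphi\|^2-(q^2+q)\|\varphi\|^2.
\]

\begin{lem}\label{l:square}
We have
\[
 |E_p(\varphi)|\le(q^4+q^3)\,|(R(t(1,\varpi^2))\varphi,\varphi)|.
\]
In particular, $E_p(\varphi)\ll q^2\|\varphi\|^2$ if $R$ is tempered.
\end{lem}

\begin{proof}
As an element of the genuine Hecke algebra, $T_2^*T_2$ is supported on the double cosets of $t(1,\varpi^i)$ with $i=0,1,2$. Its value at $1$ is $q^2+q$. On the double coset with $i=2$, which consists of $q^4+q^3$ single cosets, it has absolute value $1$.

Let $u\in\oo_p^\times$ be a nonsquare. Conjugation by $\operatorname{diag}(u,1)\in\GL(H_2)$ lifts to an automorphism of $\widetilde G_2(F_p)$ which preserves $K_2$ and multiplies a preimage of $t(1,\varpi^i)$ by the Hilbert symbol $(u,\varpi^i)=(-1)^i$. It sends $T_2$ to $-T_2$ and hence fixes $T_2^*T_2$. Thus $T_2^*T_2$ vanishes on the double coset with $i=1$, which proves the inequality. If $R$ is tempered, then the matrix coefficient is $\ll q^{-2}\|\varphi\|^2$ by \cite{chh}.
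\end{proof}

\section{Fourier--Jacobi coefficients}

In this section, we estimate $E_p$ on the restriction of $f$ to the Jacobi group, on average over $p$.

\subsection{Spectral decomposition}

For $g\in G(\A)$, put $\varphi^g(j)=f(jg)$ for $j\in\widetilde J(\A)$. Write $\varphi^g=\sum_{m\in F}\varphi^g_m$, where $z(b)$ acts on $\varphi^g_m$ by $\psi(mb)$. For $m\ne0$, let $\omega_m$ be the Heisenberg--Weil representation of $\widetilde J(\A)$ with this central character. The theta decomposition identifies the corresponding genuine part of $L^2(J(F)\backslash\widetilde J(\A))$ with
\[
 \omega_m\,\widehat\otimes\,L^2([G_2]).
\]

\begin{lem}\label{l:trivial}
For $m\ne0$, the function $\varphi^g_m$ is orthogonal to $\omega_m\otimes1$.
\end{lem}

\begin{proof}
Otherwise, for $p\notin S$, there is a nonzero $\widetilde J(F_p)$-equivariant map $\pi_p\to\omega_{m,p}$. By Frobenius reciprocity, $\pi_p^\vee$ is a quotient of the representation compactly induced from $\omega_{m,p}^\vee$.

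As in \cite{ps}, this induced representation is a quotient of the Weil representation of $\Mp(W)\times\mathrm O(V)$, where $V$ is the sum of a hyperbolic plane and a suitable quadratic line $V_0$. Indeed, realize the Weil representation on Schwartz functions on $W$ with values in the Weil representation attached to $W\otimes V_0$. At $x\in W$, the maximal unipotent subgroup of $\mathrm O(V)$ acts by the Heisenberg translations along $x\otimes V_0$. Take coinvariants with respect to a nontrivial character of this subgroup. The point $x=0$ contributes nothing, the nonzero vectors form one orbit, and the fiber at $w_1$ is $\omega_{m,p}^\vee$.

Thus $\pi_p^\vee$ is a theta lift from $\mathrm O(V)$. As it is unramified, Kudla's theorem on supercuspidal supports \cite{ku} shows that one of its Satake parameters has absolute value $q^{1/2}$. This contradicts \eqref{eq:satake}.
\end{proof}

\subsection{An estimate on average}

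Let $p\notin S$ and let $x\in W(\A)^\circ$ be such that $x_p\in\Lambda_p^\circ$. Write $x=g^{-1}w_1$ with $g_p\in K_p$. Then $\varphi^g$ is fixed by $J(\oo_p)$, and
\[
 E_p(x)=E_p(\varphi^g)
\]
does not depend on the choice of $g$. For large $P$, let $\PP$ be the set of places $p\notin S$ with $P\le q_p\le2P$, so that $\#\PP\gg P/\log P$.

\begin{prop}\label{p:average}
For $x\in W(\A)^\circ$, we have
\[
 \frac1{\#\PP}\sum_{p\in\PP,\ x_p\in\Lambda_p^\circ}|E_p(x)|\ll P^{1+\epsilon}(1+|x|)^\epsilon+P^2\NN_0(f;x).
\]
\end{prop}

\subsection{Proof of Proposition \ref{p:average}}

Write $x=\gamma g^{-1}w_1$ as in \eqref{eq:reduction}. Then $\gamma$ is a unit at every $p$ in the sum. Conjugation by $t(\gamma,1)$ preserves the measure on $[J]$ and is trivial on $\widetilde G_2(\A)$. Hence $E_p(x)=E_p(\varphi)$ for all these $p$, where $\varphi=\varphi^g$. Note that
\begin{itemize}
\item $\varphi$ is fixed by a compact open subgroup of the finite ad\`elic points of $J$, which is independent of $x$ and contains $J(\oo_p)$ for all $p\notin S$;
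\item for any element $D$ of the universal enveloping algebra of $J$ at the archimedean places, we have $\|D\varphi\|\ll(1+|x|)^{A}$ for some $A=A(D)$, since the derivatives of $f$ are bounded.
\end{itemize}
In particular, the indices $m$ which occur lie in a fixed fractional ideal contained in $\oo_S$. By Lemma \ref{l:trivial}, we have an orthogonal decomposition
\[
 \varphi=\varphi_0+\sum_{m\ne0}\sum_\sigma\varphi_{m,\sigma},\qquad\varphi_{m,\sigma}\in\omega_m\,\widehat\otimes\,\sigma,
\]
where $\sigma$ runs over the irreducible cuspidal summands of $L^2([G_2])$ and one further summand, the whole continuous spectrum. The quantity $E_p$ is additive with respect to this decomposition. We distinguish three cases.

\subsubsection{The index $0$}
Since $N_2(F)$ is amenable, the target of \eqref{eq:isometry} is tempered as a representation of $\widetilde G_2(F_p)$. By Lemma \ref{l:square}, we have
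\begin{equation}\label{eq:zero}
 E_p(\varphi_0)\ll P^2\|\varphi_0\|^2=P^2\NN_0(f;x).
\end{equation}

\subsubsection{Nonzero indices divisible by $p$}
As $|b|_p\to0$, the $K_2$-finite matrix coefficients of $\omega_{m,p}$ at $t(1,b)$ are $O(|b|_p^{1/2})$. Those of the local constituents of $\sigma$ are $O(|b|_p^{1/2-\epsilon})$ by Gelbart--Jacquet \cite{gj}. Hence $\omega_m\,\widehat\otimes\,\sigma$ is tempered as a representation of $\widetilde G_2(F_p)$ by \cite{chh}, and $E_p(\varphi_{m,\sigma})\ll P^2\|\varphi_{m,\sigma}\|^2$. Put $\|m\|=2+\sum_{v|\infty}|m|_v$. Since $m$ is divisible by $O(\log\|m\|)$ primes, we obtain
\begin{equation}\label{eq:divisible}
 \sum_{p\in\PP,\ p\mid m}|E_p(\varphi_{m,\sigma})|\ll P^2\|m\|^\epsilon\|\varphi_{m,\sigma}\|^2.
\end{equation}

\subsubsection{Indices prime to $p$}
In this case, the $U(\oo_p)$-fixed vectors in $\omega_{m,p}$ form a line, and the associated normalized matrix coefficient has absolute value $q^{-1}$ at $t(1,\varpi^2)$. Hence only the part of $\sigma$ unramified at $p$ occurs. If $\sigma$ is cuspidal, let $\beta_p,1,\beta_p^{-1}$ with $|\beta_p|\ge1$ be the Satake parameters of its lift $\Ad(\sigma)$ to $\GL_3$ \cite{gj}. If $\sigma$ is the continuous spectrum, put $\beta_p=1$. The spherical functions occurring in $\sigma$ are $O(q^{-2}|\beta_p|^2)$ at $t(1,\varpi^2)$. Thus Lemma \ref{l:square} gives
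\[
 E_p(\varphi_{m,\sigma})\ll q\,|\beta_p|^2\|\varphi_{m,\sigma}\|^2.
\]

Let $C_\sigma$ be the analytic conductor of $\Ad(\sigma)$ if $\sigma$ is cuspidal, and put $C_\sigma=1$ otherwise. If $\Ad(\sigma)$ is cuspidal, then
\[
 L(1+\epsilon,\Ad(\sigma)\times\Ad(\sigma))\ll_\epsilon C_\sigma^\epsilon
\]
by \cite{br,li1}. This Dirichlet series has nonnegative coefficients, and its coefficient at an unramified $p$ is $|\beta_p+1+\beta_p^{-1}|^2$. Hence the sum of $|\beta_p|^2$ over the unramified $p\in\PP$ is $O(P^{1+\epsilon}C_\sigma^\epsilon)$. In the remaining (dihedral or continuous) cases, the same bound holds because $|\beta_p|=1$. Therefore
\begin{equation}\label{eq:coprime}
 \sum_{p\in\PP,\ p\nmid m}|E_p(\varphi_{m,\sigma})|\ll P^{2+\epsilon}C_\sigma^\epsilon\|\varphi_{m,\sigma}\|^2.
\end{equation}

\subsubsection{Summation over the spectrum}
By \eqref{eq:zero}, \eqref{eq:divisible}, and \eqref{eq:coprime}, it remains to show that
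\begin{equation}\label{eq:sobolev}
 \sum_{m\ne0}\sum_\sigma(\|m\|C_\sigma)^\epsilon\|\varphi_{m,\sigma}\|^2\ll(1+|x|)^{A\epsilon}
\end{equation}
for $0<\epsilon\le1$ and some constant $A$. Since $\|\varphi\|\ll1$, H\"older's inequality reduces this to the case $\epsilon=1$.

The vectors in $\omega_m$ fixed by a given compact open subgroup of the finite ad\`elic points of $U$ are fixed by the principal congruence subgroup of $G_2$ of level $m\mathfrak n$, for some ideal $\mathfrak n$ independent of $m$. So, after shrinking $\mathfrak n$, any cuspidal $\sigma$ with $\varphi_{m,\sigma}\ne0$ has a nonzero vector of level $m\mathfrak n$. Hence $C_\sigma$ is bounded by a fixed polynomial in $\|m\|$ and the absolute values of the Casimir eigenvalues $\nu_\iota(\sigma)$, where $\iota$ runs over the embeddings of $F$ into $\C$.

The Lie algebra of $Z$ acts on $\varphi_{m,\sigma}$ by fixed multiples of the $\iota(m)$. Also, an element of $\mathfrak{sl}_2$ at $\iota$ acts on $\omega_m$ as $\iota(m)^{-1}$ times a quadratic element of the enveloping algebra of $U$. Hence there is an element of the enveloping algebra of $J$ which acts on every $\omega_m\,\widehat\otimes\,\sigma$ with $\sigma$ cuspidal by $\iota(m)^2\nu_\iota(\sigma)$. Finally, $|\iota(m)|^{-1}\ll\|m\|^{[F:\Q]}$ since $m$ lies in a fixed fractional ideal. Thus the left-hand side of \eqref{eq:sobolev} for $\epsilon=1$ is bounded by a finite sum of terms $\|D\varphi\|^2$. This proves \eqref{eq:sobolev} and hence Proposition \ref{p:average}.

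\section{Proof of Proposition \ref{p:decay}}\label{s:recip}

In this section, we exchange $T_1$ and $T_2$ by Poisson summation and combine the preceding estimates.

\subsection{A reciprocity formula}

For a Schwartz--Bruhat function $\Phi$ on $W(\A)$, put
\[
 \widehat\Phi(x)=\int_{W(\A)}\Phi(x')\psi(\langle x,x'\rangle)\,dx'.
\]
This transform commutes with $G(\A)$, so that $\sum_{\xi\in W(F)}\Phi(g^{-1}\xi)=\sum_{\xi\in W(F)}\widehat\Phi(g^{-1}\xi)$. Let $f'$ be any smooth vector in $\pi$. Integrating against $|f'(g)|^2$ over $[G]$ and unfolding the sums over $\xi\ne0$, we obtain
\begin{equation}\label{eq:poisson}
 \Phi(0)\|f'\|^2+\int_{W(\A)}\Phi(x)\NN(f';x)\,dx=\widehat\Phi(0)\|f'\|^2+\int_{W(\A)}\widehat\Phi(x)\NN(f';x)\,dx.
\end{equation}
Everything converges absolutely because $f'$ is bounded.

For $p\notin S$, we write $x=(x^p,x_p)$, where $x^p$ is the component away from $p$.

\begin{prop}\label{p:recip}
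Let $\Phi^p$ be a Schwartz--Bruhat function of $x^p$ such that $\Phi^p(0)=0$. Then
\begin{multline*}
 (q^2-1)\int\Phi^p(x^p)\,\NN(T_1f;(x^p,\varpi^{-1}w_1))\,dx^p+\int_{x_p\in\Lambda}\Phi^p(x^p)\,\NN(T_1f;x)\,dx\\
 =q^2\widehat\Phi^p(0)\|T_1f\|^2+(1-q^{-2})\int\widehat\Phi^p(x^p)\,\NN(T_2f;(x^p,w_1))\,dx^p
 +q^2\int_{x_p\in\varpi\Lambda}\widehat\Phi^p(x^p)\,\NN(T_1f;x)\,dx.
\end{multline*}
\end{prop}

\begin{proof}
Let $L_i\subset\Lambda$ be the preimage of $\overline H_i$. The lattice $\varpi^{-1}L_1$ has volume $q^2$ and its dual is $L_2$. We apply \eqref{eq:poisson} with
\[
 f'=T_1f,\qquad\Phi=\Phi^p\otimes1_{\varpi^{-1}L_1},\qquad\widehat\Phi=q^2\,\widehat\Phi^p\otimes1_{L_2}.
\]
The group $K'$ fixes $T_1f$. It acts transitively on $\varpi^{-1}L_1\smallsetminus\Lambda$, which has volume $q^2-1$, and on $L_2\smallsetminus\varpi\Lambda$, which has volume $q^{-2}-q^{-4}$. Finally, $\pi(s)T_1f=T_2f$ implies that $\NN(T_1f;(x^p,w_2))=\NN(T_2f;(x^p,w_1))$.
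\end{proof}

\subsection{The test function}

Let $y$ be large and put
\[
 P=y^{\frac45},\qquad\rho=P^{-\frac34},\qquad\text{so that}\quad y=\rho P^2.
\]
By the unit theorem, there is a compact subset $\mathcal D$ of $\prod_{v\in S}(W(F_v)\smallsetminus\{0\})$ which meets the $\oo_S^\times$-orbit of every $x_S$ with $\frac18\le|x_S|\le2$. Fix a nonnegative function $\phi\in C_c^\infty(W(F_S))$ such that $\phi\ge1$ on $\mathcal D$ and $\phi(0)=0$. Put
\[
 \Psi(x)=\phi(\lambda(\rho)^{-1}x_S)\prod_{p\notin S}1_{\Lambda_p}(x_p),\qquad\text{so that}\quad
 \widehat\Psi(x)=\rho^4\widehat\phi(\lambda(\rho)x_S)\prod_{p\notin S}1_{\Lambda_p}(x_p).
\]
Then we have
\begin{equation}\label{eq:norms}
 \widehat\Psi(0)=\int\Psi(x)\,dx\ll\rho^4,\qquad\int|\widehat\Psi(x)|\,dx\ll1,\qquad\int|\widehat\Psi(x)|(1+|x|)^\epsilon\,dx\ll P^\epsilon.
\end{equation}
For $p\in\PP$, write $\Psi=\Psi^p\otimes1_{\Lambda_p}$. We apply Proposition \ref{p:recip} with $\Phi^p=\Psi^p$ and denote the common value of the two sides by $\mathcal R_p$.

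\subsection{The left-hand side}

Of the neighbors occurring in $T_1$, exactly $q^2$ are of the form $z(b)a\Lambda$ with $b\in\oo_p/\varpi^2\oo_p$. Let $g\in G(\A)$ be such that $g_p=a$. Since $a$ normalizes $Z(F_p)$ and $Z$ is central in $J$, each of these neighbors contributes $f_Z(jg\tilde a)$ to $(T_1f)_Z(jg)$. The other $q$ neighbors contribute at most $q\|f\|_\infty$ in total. Hence
\[
 \NN(T_1f;(x^p,\varpi^{-1}w_1))\ge\NN_0(T_1f;(x^p,\varpi^{-1}w_1))\ge\tfrac12q^4\,\NN_0(f;(x^p,\varpi^{-2}w_1))-q^2\|f\|_\infty^2.
\]

Let $x\in W(\A)^\circ$ satisfy $y/2\le|x|\le2y$. After multiplying by an element of $F^\times$, we may assume that $x_p\in\varpi^{-2}\Lambda_p^\circ$ and that $x_v\in\Lambda_v^\circ$ for all other $v\notin S$. Then $\rho/8\le|x_S|\le2\rho$. After multiplying further by an $S$-unit, we have $\Psi^p(x^p)\ge1$. Since $K_p$ acts transitively on $\varpi^{-2}\Lambda_p^\circ$, which has volume at most $q^8$, it follows that
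\[
 \int\Psi^p(x^p)\,\NN_0(f;(x^p,\varpi^{-2}w_1))\,dx^p\ge q^{-8}y^4M_f(y)\gg\rho^4M_f(y).
\]
The second term on the left-hand side of Proposition \ref{p:recip} is nonnegative. Thus we obtain
\begin{equation}\label{eq:lower}
 P^6\rho^4M_f(y)\ll\mathcal R_p+P^4\rho^4.
\end{equation}

\subsection{The right-hand side}

By Lemma \ref{l:hecke} and \eqref{eq:norms}, the first term is $O(P^4\rho^4)$. In the third term, the domain $\varpi\Lambda$ is $K$-invariant of volume $q^{-4}$, so we may replace $|T_1f|^2$ by its average over $K$. By Lemma \ref{l:hecke} again, this term is $O(q^2\cdot q^{-4}\cdot q^3)=O(P)$.

In the second term, we have
\[
 \NN(T_2f;(x^p,w_1))=(q^2+q)\,\NN(f;(x^p,w_1))+E_p((x^p,w_1)).
\]
To handle the first summand, we apply \eqref{eq:poisson} to $f$ and $\Psi$. Since $\Psi(0)=0$, this gives
\[
 (1-q^{-4})\int\widehat\Psi^p(x^p)\,\NN(f;(x^p,w_1))\,dx^p
 =\int\Psi(x)\NN(f;x)\,dx-\widehat\Psi(0)\|f\|^2-\int_{x_p\in\varpi\Lambda}\widehat\Psi(x)\NN(f;x)\,dx,
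\]
which is $O(\rho^4+P^{-4})$. Altogether, we have
\[
 \mathcal R_p\ll P^4\rho^4+P+\int_{x_p\in\Lambda_p^\circ}|\widehat\Psi(x)|\,|E_p(x)|\,dx.
\]
The function $\widehat\Psi$ does not depend on $p$. We may therefore average over $p\in\PP$ and apply Proposition \ref{p:average}. In view of \eqref{eq:norms}, \eqref{eq:lower}, and $\rho^4=P^{-3}$, we obtain
\begin{equation}\label{eq:key}
 P^3M_f(y)\ll P^{1+\epsilon}+P^2\int_{W(\A)}|\widehat\Psi(x)|\,\NN_0(f;x)\,dx.
\end{equation}

\subsection{Iteration}

Suppose that $M_f(y')\ll y'^{-\theta}$ for all $y'>0$, for some $0\le\theta<2$. This holds for $\theta=0$. For a fixed Schwartz--Bruhat function $\Phi$ and any $A>1$, we have the standard estimate $\sum_{\gamma\in F^\times}|\Phi(\gamma x)|\ll|x|^{-A}$. Taking $A=2$ and $A=6$, we obtain
\[
 \sum_{\gamma\in F^\times}|\widehat\Psi(\gamma x)|\ll\rho^4\min\{(\rho|x|)^{-2},(\rho|x|)^{-6}\}.
\]
Hence
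\[
 \int_{W(\A)}|\widehat\Psi(x)|\,\NN_0(f;x)\,dx\ll\sum_{i\in\Z}\min\{(2^i\rho)^2,(2^i\rho)^{-2}\}\,M_f(2^i)\ll\rho^\theta.
\]
Inserting this into \eqref{eq:key}, we find that
\[
 M_f(y)\ll P^{-2+\epsilon}+P^{-1-\frac34\theta}\ll y^{-\frac85+\epsilon}+y^{-\frac{4+3\theta}5}
\]
for large $y$. Since $M_f$ is bounded, we may thus replace $\theta$ by $\min\{\frac85-\epsilon,\frac{4+3\theta}5\}$. Starting from $\theta=0$, we obtain successively $\theta=\frac45$, $\frac{32}{25}$, $\frac{196}{125}$, and $\frac85-\epsilon$. This completes the proof of Proposition \ref{p:decay}, and hence that of Theorem \ref{t:main}.

\appendix

\section{A local Whittaker integral}

In this appendix, we compute the local integral used in \S\ref{s:whittaker}. The argument follows Casselman--Shalika \cite{cs} and Bump--Friedberg--Hoffstein \cite{bfh1}. Let $p\notin S$, and give $N(\oo_p)$ volume $1$.

\begin{lem}\label{l:unram}
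Let $f_p\in\pi_p$ be an unramified unit vector and let $d\in\varpi\oo_p^\times$. Then
\[
 I_{\{p\},d}(f_p)=\frac{\zeta_p(2)\zeta_p(4)}{L(1,\Pi_p,\Sym^2)}.
\]
\end{lem}

\begin{proof}
Let $\mathcal J(\alpha)$ be the Jacquet integral, with respect to $\psi_{N,d}$, of the normalized unramified vector in the genuine principal series with parameters $\alpha=(\alpha_1,\alpha_2)$. It is a polynomial in $\alpha_1\alpha_2^{-1}$ and $\alpha_2$ with constant term $1$. We claim that it is equal to
\[
 \Delta(\alpha)=(1-q^{-1}\alpha_1\alpha_2^{-1})(1-q^{-1}\alpha_1\alpha_2)(1-q^{-1}\alpha_1^2)(1-q^{-1}\alpha_2^2).
\]

Consider first the Jacquet integrals of rank one. For the short simple root, the cover splits over the corresponding $\SL_2$ and the integral is $1-q^{-1}\alpha_1\alpha_2^{-1}$. For the long simple root, it is
\[
 1+\sum_{i\ge1}(q^{-1}\alpha_2)^i\int_{|b|=q^i}\gamma(b)\psi(-db)\,db,
\]
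where the Weil factor $\gamma(b)$ is $1$ for even $i$, and is a constant times the quadratic residue symbol of $\varpi^ib$ for odd $i$. Since $d$ has valuation $1$, the inner integral is $-q$ for $i=2$ and vanishes otherwise. So we obtain $1-q^{-1}\alpha_2^2$.

On a Levi subgroup of semisimple rank one, the unramified Whittaker function with value $1$ at the identity is unchanged when the simple reflection is applied to $\alpha$, by the uniqueness of Whittaker models. By induction in stages, the quotient of $\mathcal J$ by each rank one integral is therefore invariant under the corresponding reflection. That reflection permutes the other three factors of $\Delta$. Hence $\mathcal J/\Delta$ is invariant under the Weyl group, and in particular under $\alpha\mapsto\alpha^{-1}$. Since $\Delta(\alpha)$ and $\Delta(\alpha^{-1})$ are coprime, $\mathcal J/\Delta$ is a Laurent polynomial. It is also a power series in $\alpha_1\alpha_2^{-1}$ and $\alpha_2$ with constant term $1$. Being invariant under inversion, it is equal to $1$. This proves the claim.

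By \cite[\S2]{lm1}, the regularized integral of a matrix coefficient of a principal series is the product of the two Jacquet integrals, provided that the pairing is defined by integration over the big cell. (The proof applies equally to $\Mp_4$.) The pairing of the two normalized unramified vectors is $\zeta_p(1)^2/(\zeta_p(2)\zeta_p(4))$. Since $\Delta(\alpha)\Delta(\alpha^{-1})=\zeta_p(1)^2/L(1,\Pi_p,\Sym^2)$, the lemma follows.
\end{proof}

\end{document}
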